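# Convex corners always scatter, but saddle corners need not

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension a non-smooth boundary point of a convex penetrable body scatters every incident wave, provided the contrast is continuous and nonzero there. We then show that this fails for general Lipschitz corners. For every wavenumber there is a medium in $\mathbb R^3$, with smooth positive contrast and a conical boundary point, that does not scatter a certain Herglotz wave. Its tangent cone is a monkey saddle. In dimensions $n\ge3$, such cones give a negative answer to a regularity question of Salo and Shahgholian.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded and open, let $q\in L^\infty(\Omega)$ be the contrast, and let $k>0$. An *incident wave* is a nonzero entire solution $v$ of $\Delta v+k^2v=0$. The scattered wave is the outgoing solution of
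$$\Delta w+k^2(1+q\chi_\Omega)w=-k^2q\chi_\Omega v. \tag{1}$$
We say that $v$ *does not scatter* if the far-field pattern of $w$ vanishes. By Rellich's lemma, $w$ then vanishes in the unbounded component of $\mathbb R^n\setminus\overline\Omega$.

Does a corner of $\Omega$ at which $q\neq0$ force every incident wave to scatter?

### Known results

- Blåsten, Päivärinta and Sylvester [2] proved this for rectangular corners.
- Päivärinta, Salo and Vesalainen [9] treated convex planar sectors, and convex circular cones in $\mathbb R^3$ outside a countable set of angles. Elschner and Hu [7] treated curvilinear polygons, edges and all circular cones.
- For more general cross-sections in $\mathbb R^3$, Blåsten and Pohjola [1] obtained a generic result. Along certain deformations of a circular cone into a star-shaped one, all but countably many cones always scatter.
- Cakoni and Vogelius [4] and Salo and Shahgholian [10] treated general Lipschitz singularities, assuming that $v\ne0$ at the singular point.
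- Salo and Shahgholian [11] removed that assumption for convex or piecewise $C^1$ planar domains, and for edges in higher dimensions.

See [5] for a recent survey. The remaining case is a general vertex in dimension $n\geq3$ at which $v$ vanishes. It leads to the following model problem on a cone $C$:
$$\Delta u=H\chi_C\ \text{ in }\mathbb R^n,\qquad u=0\ \text{ a.e. outside }C,\qquad u\text{ homogeneous of degree }m+2. \tag{2}$$
Here $H\neq0$ is a real homogeneous harmonic polynomial of degree $m$, and $u\in W^{2,p}_{\rm loc}$ for all $p<\infty$.

For Lipschitz domains in the plane, [11] shows that only half-planes arise in (2). It leaves open whether vertices can arise when $n\ge3$, and asks whether Lipschitz free boundaries with a harmonic polynomial right-hand side must be $C^1$.

### New results

We make the following assumptions at $x_0\in\partial\Omega$. Relations between measurable sets are understood up to null sets.

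- **(A1)** Almost every point of $\mathbb R^n\setminus\Omega$ near $x_0$ lies in the unbounded component of $\mathbb R^n\setminus\overline\Omega$.
- **(A2)** $q(x)\to q_0\ne0$ as $x\to x_0$ in $\Omega$.
- **(A3)** As $\rho\to0$, the indicator of $(\Omega-x_0)/\rho$ converges in $L^1_{\rm loc}$ to that of a cone $C$. Both $C$ and its complement have positive measure.

**Theorem A.** *Assume (A1)–(A3), and suppose that $C$ is not a half-space. Every incident wave scatters, at every wavenumber, in each of these cases:*

1. *$C\cap(-C)$ is a null set, for example if $C$ lies in a half-space;*
2. *$C$ contains a half-space;*
3. *$C=-C$.*

No regularity of the cross-section is needed, and there are no exceptional cones.

**Corollary.** *Let $\Omega\subset\mathbb R^n$ be convex, and let $q\in C(\overline\Omega)$ have no zero on $\partial\Omega$. If some incident wave does not scatter, then $\partial\Omega$ is $C^1$.*

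Some condition on $C$ is necessary. In cylindrical coordinates $(r,\theta,z)$ on $\mathbb R^3$, define the harmonic quartics
$$H_\delta=r^4-8r^2z^2+\tfrac83z^4+2\delta\,zr^3\cos3\theta .$$

**Theorem B.** *For every sufficiently small $\varepsilon>0$ there are $\delta\in(-9\varepsilon,-7\varepsilon)$ and a real-analytic periodic function $g(\theta)=2\varepsilon\cos3\theta+O(\varepsilon^3)$ such that (2) has a solution with $H=H_\delta$ and*
$$C=C_\varepsilon:=\{z>r\,g(\theta)\}.$$

The Lipschitz cones $C_\varepsilon\times\mathbb R^{n-3}$ are not half-spaces. So the question from [11] has a negative answer for every $n\ge3$, with $m=4$.

**Theorem C.** *For every $k>0$ there are a bounded Lipschitz domain $\Omega\subset\mathbb R^3$, a contrast $q>0$ on $\overline\Omega$, and a nonzero Herglotz wave that does not scatter. The domain is homeomorphic to a ball and has connected exterior. Its boundary is smooth except at $0$, where its tangent cone is one of the cones $C_\varepsilon$. One can arrange either of the following:*

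*(a) $q$ is the restriction of a function in $C^\infty(\mathbb R^3)$;*

*(b) $\Omega$ coincides with $C_\varepsilon$ near $0$, and $q$ is Lipschitz.*

The contrast in Theorem C is not constant. We do not classify all solutions of (2).

### Method

Our approach resembles the one used by Diao, Fei and Liu [6], following [2], to show that transmission eigenfunctions vanish at corners. One freezes the coefficients at the vertex and applies Green's identity with special solutions, which reduces the problem to explicit integrals over the tangent cone.

For Theorem A we replace the exponential test solutions by a quadratic Green identity, which has a sign after antipodal symmetrization. For Theorem B we deform the cone until all the analogous integrals vanish.

## 2. Reduction to the tangent cone

**Lemma 1.** *Assume (A1)–(A3). If some incident wave does not scatter, then (2) has a solution for some $H\ne0$.*

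*Proof.* Take $x_0=0$. The first nonzero Taylor term $H$ of $v$ is harmonic; let $m$ be its degree. We have $w\in W^{2,p}_{\rm loc}$ for all $p<\infty$, and $w=0$ a.e. outside $\Omega$ near $0$.

We first show that $N(\rho)=\sup_{B_\rho}|w|$ is $O(\rho^{m+2})$, by a compactness argument as in [11]. Suppose not, and let $\rho_j$ maximize $N(\rho)\rho^{-m-2}$ on $[1/j,1]$. The maxima tend to infinity, and $\rho_j\to0$. The functions $w_j=w(\rho_j\,\cdot)/N(\rho_j)$ satisfy
$$\sup_{B_1}|w_j|=1,\qquad \sup_{B_R}|w_j|\le R^{m+2}\quad(1\le R\le1/\rho_j).$$
By (1), $\Delta w_j\to0$ in $L^\infty_{\rm loc}$. A subsequence therefore converges in $C^1_{\rm loc}$ to a nonzero harmonic function. This function vanishes a.e. outside $C$, which is impossible.

Interior $W^{2,p}$ estimates now show that a subsequence of $-w(\rho\,\cdot)/(k^2q_0\rho^{m+2})$ converges in $C^1_{\rm loc}$. The limit $u$ satisfies $\Delta u=H\chi_C$ and vanishes a.e. outside $C$.

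Such a function is unique, because the difference of two is harmonic and vanishes on a set of positive measure. By scaling, $u$ is therefore homogeneous of degree $m+2$. Finally, take real or imaginary parts. ∎

## 3. Proof of Theorem A

Let $S=S^{n-1}$. Let $\mathcal H_l$ be the space of real spherical harmonics of degree $l$, with eigenvalue $\lambda_l=l(l+n-2)$. Put
$$L=\Delta_S+\lambda_{m+2},\qquad M=\Delta_S+\lambda_m .$$
For real $f\in H^2(S)$ with components $f_l\in\mathcal H_l$, define
$$Q(f)=\int_S Lf\,Mf=\sum_{l\ge0}(\lambda_l-\lambda_m)(\lambda_l-\lambda_{m+2})\|f_l\|^2. \tag{3}$$
The coefficient is negative only for $l=m+1$, and zero only for $l=m$ and $l=m+2$. In particular, adding an element of $\mathcal K=\mathcal H_m\oplus\mathcal H_{m+2}$ to $f$ does not change $Q(f)$.

Write $f^*(x)=(-1)^mf(-x)$. We shall use that the first and second derivatives of an $H^2$ function vanish a.e. on its zero set.

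**Lemma 2.** *Suppose $f\in H^2(S)$ vanishes a.e. outside a set $E$ with $|E\cap(-E)|=0$. Then $Q(f)\ge0$, and equality implies $f+f^*\in\mathcal K$.*

*Proof.* The cross terms in $Q(f+f^*)$ vanish a.e., so $Q(f+f^*)=2Q(f)$. By parity, $f+f^*$ has no component of degree $m+1$. Apply (3). ∎

The next lemma uses an orthogonality argument that goes back to Brelot and Choquet [3].

**Lemma 3.** *Let $P\neq0$ be a homogeneous polynomial of degree $m+2$ with $P|_S\in\mathcal K$. Suppose that $P\chi_C$ agrees a.e. with a $C^1$ function, and that $C$ and its complement have positive measure. Then $C$ is a half-space.*

*Proof.* Let $T$ be the product of the distinct real irreducible factors of $P$ that have multiplicity at least two. Write $P=T^2T_1$. If $\deg T\ge2$, then $\deg T_1\le m-2$. Hence $0=\int_SPT_1=\int_ST^2T_1^2$, which is impossible. So $\deg T\le1$.

If $u=P\chi_C$ is $C^1$, then $(u,\nabla u)=\chi_C\,(P,\nabla P)$ a.e. Thus $\chi_C$ is a.e. locally constant on the set where $(P,\nabla P)\neq0$.

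Outside $\{T=0\}$, the common zeros of $P$ and $\nabla P$ are singular zeros of the square-free part of $P$. They lie in an algebraic set of dimension at most $n-2$, which cannot disconnect a connected open set. So $\chi_C$ is a.e. constant on each component of $\{T\ne0\}$. It follows that $T$ is linear and $C$ is a half-space. ∎

*Proof of Theorem A.* Suppose some wave does not scatter, and take $u$ from Lemma 1. Put $\omega=C\cap S$ and $\varphi=u|_S$. Then $L\varphi=H\chi_\omega$, and $M\varphi=0$ a.e. outside $\omega$. Green's identity gives
$$Q(\varphi)=\int_SH\,M\varphi=\int_S\varphi\,MH=0. \tag{4}$$

*Case 1.* By Lemma 2, $\varphi+\varphi^*\in\mathcal K$. Hence $L(\varphi+\varphi^*)=H(\chi_\omega+\chi_{-\omega})$ is a polynomial on $S$. It equals $H$ on $\omega$, and therefore everywhere. Let $P\neq0$ be the homogeneous polynomial of degree $m+2$ that extends $\varphi+\varphi^*$. Then $u=P\chi_C$, and Lemma 3 shows that $C$ is a half-space.

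*Case 2.* We may assume that $\omega$ contains the hemisphere $S_+=\{x_n>0\}$. Put $\kappa=\lambda_{m+2}-\lambda_m$ and $\psi=H-\kappa\varphi$. Then
$$Q(\psi)=0,\qquad L\psi=\kappa H(1-\chi_\omega),$$
so $L\psi=0$ on $S_+$.

Write $x=(\sigma\sin\vartheta,\cos\vartheta)$ with $\sigma\in S^{n-2}$. Split $\psi=\psi_1+\psi_2$, where $\psi_1$ is the projection onto harmonics in $\sigma$ of degree at most $m+2$. For $n=2$, take $\psi_1=\psi$. This orthogonal projection commutes with $\Delta_S$ and fixes $\mathcal H_l$ for $l\le m+2$. Therefore $Q(\psi)=Q(\psi_1)+Q(\psi_2)$, and $Q(\psi_2)>0$ unless $\psi_2=0$.

We claim that $\psi_1$ agrees on $S_+$ with some $Z\in\mathcal H_{m+2}$. For $n=2$ this is immediate. For $n\geq 3$, fix a harmonic in $\sigma$ of degree $j\le m+2$. The separated equation in $\vartheta$ has exponents $j$ and $3-n-j$ at $\vartheta=0$, so its bounded solutions form a one-dimensional space. A spherical harmonic of degree $m+2$ supplies a nonzero bounded solution. This proves the claim.

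Lemma 2, applied to $f=\psi_1-Z$, gives $Q(\psi_1)=Q(f)\ge0$. Hence $\psi_2=0$ and $f+f^*\in\mathcal K$. On the lower hemisphere, $\psi=Z+f+f^*$ is thus a polynomial, and so is $L\psi=\kappa H(1-\chi_\omega)$. The latter equals $\kappa H$ on a set of positive measure, hence on the whole lower hemisphere. So $\omega=S_+$.

*Case 3.* The uniqueness noted in Lemma 1 gives $\varphi=\varphi^*$. By (3) and (4), $\varphi\in\mathcal K$. Since $\varphi$ vanishes on a set of positive measure, $\varphi=0$. This contradicts $L\varphi=H\chi_\omega\neq0$. ∎

*Proof of the Corollary.* Assumptions (A1)–(A3) hold at every boundary point, and the tangent cone lies in a half-space. By Theorem A it is a half-space. A convex body with a unique supporting hyperplane at every boundary point has $C^1$ boundary. ∎

## 4. Proof of Theorem B

Now $n=3$, $m=4$ and $L=\Delta_S+42$. The polynomial
$$\Phi_\delta=z^2\left(\tfrac12r^4-\tfrac43r^2z^2+\tfrac4{15}z^4+\tfrac{\delta}3\,zr^3\cos3\theta\right)$$
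satisfies $\Delta\Phi_\delta=H_\delta$, so it solves the model problem in $\{z>0\}$. We bifurcate from this solution.

Call a function *symmetric* if it is even and $2\pi/3$-periodic in $\theta$. Put $E=e^{3i\theta}$, and write $\widehat f_j$ for the coefficient of $E^j$ in $f(\theta)$.

For $j\ge0$, let $F_j=f_j(z)\cos3j\theta$ be a nonzero real solution of $LF_j=0$ on the sphere minus the south pole. Thus $f_j$ is an associated Legendre function regular at $z=1$. The functions $F_0,F_1,F_2$ are spherical harmonics of degree $6$ and orders $0,3,6$. We have
$$\begin{aligned}
&f_j'(0)=0\neq f_j(0)&&(j=0,2),\\
&f_1(0)=0\neq f_1'(0),\\
&f_j(0)f_j'(0)\ne0&&(j\ge3).
\end{aligned}\tag{5}$$
The first two lines follow from parity. If the third failed, reflection across the equator would give a spherical harmonic of degree $6$ and order $3j>6$.

Fix a smooth function $\Xi=\Xi_0(z)\cos3\theta$ on $S^2$, compactly supported in $\{0<z<1\}$, with $\int\Xi F_1\ne0$.

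### Step 1. Reduction to one scalar equation

We first look for a domain $\omega$ close to $S_+$, a function $\varphi$ and a number $t$ such that
$$L\varphi=H_\delta+t\,\Xi\ \text{ in }\omega,\qquad \varphi=|\nabla\varphi|=0\ \text{ on }\partial\omega. \tag{6}$$

Use the stereographic coordinate $\zeta$ in which $S_+$ is the unit disc $\mathbb D$. The metric is $\mu|d\zeta|^2$, with $\mu=4(1+|\zeta|^2)^{-2}$. Fix a large integer $N$; $N=100$ suffices. We seek $\omega=f(\mathbb D)$ and $\psi=\varphi\circ f$ in the following Banach spaces:

- $f=\sum_{j\ge0}c_j\zeta^{3j+1}$ has real coefficients and belongs to $C^{N+1,1/2}(\overline{\mathbb D})$;
- $\psi\in C^{N+2,1/2}(\overline{\mathbb D})$ is real and symmetric, with zero Cauchy data.

For $f$ near the identity, (6) becomes
$$\mathcal F(\psi,f,t,\delta):=\Delta\psi+|f'|^2(\mu\circ f)\big(42\psi-(H_\delta+t\Xi)\circ f\big)=0 .$$
The map $\mathcal F$ is smooth, with values in the symmetric functions of class $C^{N,1/2}$. It vanishes at $(\varphi_0,\mathrm{id},0,0)$, where $\varphi_0=\Phi_0|_{S^2}$.

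The function $\varphi_0\circ f$ satisfies the differential equation with $t=\delta=0$ for every holomorphic $f$. Differentiating this identity shows that the derivative of $\mathcal F$ in $(\psi,f,t)$ at the base point is
$$(\dot\psi,\dot f,\dot t)\mapsto\mu\,(LV-\dot t\,\Xi),\qquad V=\dot\psi-\nabla\varphi_0\cdot\dot f. \tag{7}$$
Here $\dot f$ is regarded as a planar vector field.

The product $\nabla\varphi_0\cdot\dot f$ vanishes on $\partial\mathbb D$. Its Laplacian lies in $C^{N,1/2}$, because $\dot f$ is harmonic. Schauder theory therefore puts it in $C^{N+2,1/2}$. On $\partial\mathbb D$ the Hessian of $\varphi_0$ is $\nu\otimes\nu$, where $\nu$ is the outer normal. Hence
$$V=0,\qquad\partial_\nu V=-\operatorname{Re}(\dot f/\zeta)\quad\text{on }\partial\mathbb D .$$
By Privalov's theorem on conjugate functions, any symmetric $\partial_\nu V\in C^{N+1,1/2}$ determines a unique $\dot f$ in our space. So $(\dot\psi,\dot f)\mapsto V$ is an isomorphism onto the symmetric $C^{N+2,1/2}$ functions that vanish on $\partial\mathbb D$.

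By odd reflection, the symmetric Dirichlet kernel of $L$ on $S_+$ is spanned by $F_1$. The Fredholm alternative and $\int\Xi F_1\ne0$ show that (7) is onto. Its kernel is given by $V\in\mathbb RF_1$ and $\dot t=0$.

By the implicit function theorem, the zeros of $\mathcal F$ near the base point form a smooth two-dimensional manifold $\mathcal M$. On $\mathcal M$ we have $\omega=\{z>rg(\theta)\}\cap S^2$, where $g$ is symmetric and jointly $C^N$ in $\theta$ and the point of $\mathcal M$. Along the kernel of (7), the variation $\dot g=-\operatorname{Re}(\dot f/\zeta)$ is a nonzero multiple of $\cos3\theta$.

It remains to find non-flat points of $\mathcal M$ at which $t=0$.

### Step 2. Green's identities

Put $h=\delta(E+E^{-1})$ and $\tau=z/r$. Then
$$H_\delta=r^4K,\qquad K=1+h\tau-8\tau^2+\tfrac83\tau^4 .$$
Write the harmonic function $|x|^{-7}F_j(x/|x|)$ as $r^{-7}G_j(\tau)\cos3j\theta$. Then $G_j(0)=f_j(0)$ and $G_j'(0)=f_j'(0)$. Harmonicity gives
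$$G_j^{(i+2)}(0)=-\big((7+i)^2-9j^2\big)G_j^{(i)}(0). \tag{8}$$

Green's identity, applied to $\varphi$ and to $\Phi_\delta$, gives $\int_\omega(H_\delta+t\Xi)F_j=0$ and $\int_{S_+}H_\delta F_j=0$. On the sphere the area element is $r^3\,d\tau\,d\theta$. Subtracting the two identities, we obtain
$$t\int\Xi F_j=\int_0^{2\pi}\cos3j\theta\int_0^{g(\theta)}K\,G_j\,d\tau\,d\theta. \tag{9}$$

Define $m_i=\int_0^g\tau^iK\,d\tau$. Define operators $T_0=T_1=1$ and $T_{i+2}=-((7+i)^2+\partial_\theta^2)T_i$, and set
$$P=\sum_{i=0,2,4,6}\frac{T_im_i}{i!},\qquad A=\sum_{i=1,3,5}\frac{T_im_i}{i!}.$$
Since $P=g$ to first order, $\varepsilon:=\widehat P_1$ and $\delta$ are local coordinates on $\mathcal M$. Write $s=(\varepsilon,\delta)$. Our choice of $N$ allows Taylor expansion in $s$ to order eight, together with all the $\theta$-derivatives used below.

Expand $G_j$ in (9) and use (8). For each fixed $j$,
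$$\frac t{2\pi}\int\Xi F_j=f_j(0)\widehat P_j+f_j'(0)\widehat A_j+O(|s|^8).$$
The left side vanishes unless $j=1$. By (5), there are nonzero real constants $\Lambda_j$ and $c_*$ such that
$$\widehat P_0,\ \widehat P_2=O(|s|^8),\qquad \widehat P_j=\Lambda_j\widehat A_j+O(|s|^8)\quad(j\ge3), \tag{10}$$
$$t=c_*\widehat A_1+O(|s|^8). \tag{11}$$

### Step 3. The leading term of $t$

Both $P$ and $A$ are polynomials in $g$, $h$ and their derivatives. The terms of $P$ have odd degree, and those of $A$ have even degree. Explicitly,
$$P=g+\tfrac12hg^2-\tfrac16(65+\partial_\theta^2)g^3+(\text{degree}\ge5),$$
$$A=\tfrac12g^2+\tfrac13hg^3-\tfrac1{24}(112+\partial_\theta^2)g^4+(\text{degree}\ge6).$$
Repeated substitution inverts the first relation up to $O(|s|^8)$. The inverse contains only odd degrees, and begins
$$g=P-\tfrac12hP^2+\tfrac16(65+\partial_\theta^2)P^3+\cdots .$$
Therefore
$$A=\tfrac12P^2+\mathcal A_4(P,h)+\mathcal A_6(P,h)+O(|s|^8), \tag{12}$$
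where $\mathcal A_d$ is a homogeneous differential polynomial of degree $d$ with constant coefficients. The quartic term is
$$\begin{aligned}
\mathcal A_4&=-\tfrac16hP^3+\tfrac16P(65+\partial_\theta^2)P^3-\tfrac1{24}(112+\partial_\theta^2)P^4\\
&=-\tfrac16hP^3+\tfrac{37}6P^4+\tfrac13P^3P''+\tfrac12P^2(P')^2 .
\end{aligned}$$

Write $P=p+X$, with $p=\varepsilon(E+E^{-1})$. We determine the Taylor coefficients of $X$ from (10), one Fourier mode at a time.

Since $A=O(|s|^2)$, we first get $X=O(|s|^2)$. The function $p^2$ has only the modes $0,\pm2$. So (10) and (12) give $X=O(|s|^3)$, and then $X=O(|s|^4)$. The function $\mathcal A_4(p,h)$ has only the modes $0,\pm2,\pm4$, and its $E^4$ coefficient is
$$\alpha=-\tfrac16\delta\varepsilon^3+\left(\tfrac{37}6-3-\tfrac92\right)\varepsilon^4=-\tfrac16\varepsilon^3(\delta+8\varepsilon).$$
Hence
$$X=\Lambda_4\,\alpha\,(E^4+E^{-4})+O(|s|^5).$$
Substituting this in (12) gives
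$$A=\left[\tfrac12p^2+\mathcal A_4(p,h)+\mathcal A_6(p,h)\right]+pX+\Lambda_4\alpha\,\mathcal D(E^4+E^{-4})+O(|s|^8),$$
where $\mathcal D$ is the linearization of $\mathcal A_4$ at $p$:
$$\mathcal DY=-\tfrac12hp^2Y+\tfrac{74}3p^3Y+p^2p''Y+\tfrac13p^3Y''+p(p')^2Y+p^2p'Y' .$$

We now extract the coefficient of $E^1$.

- The bracket has only even modes, so it contributes nothing.
- The term $pX$ contributes $\varepsilon(\widehat P_0+\widehat P_2)=O(|s|^8)$.
- In the last term, only products of $E^4$ with three factors $E^{-1}$ contribute. The $E^1$ coefficient of $\mathcal DE^4$ is
$$-\tfrac12\delta\varepsilon^2+\left(\tfrac{74}3-9-48-9+36\right)\varepsilon^3=-\tfrac16\varepsilon^2(3\delta+32\varepsilon).$$

By (11),
$$t=\frac{c_*\Lambda_4}{36}\,\varepsilon^5(\delta+8\varepsilon)(3\delta+32\varepsilon)+O(|s|^8). \tag{13}$$

The polynomial $\varepsilon^5(\delta+8\varepsilon)(3\delta+32\varepsilon)$ equals $-5\varepsilon^7$ at $\delta=-9\varepsilon$, and $11\varepsilon^7$ at $\delta=-7\varepsilon$. For small $\varepsilon>0$, the continuous function $t$ therefore vanishes at some $\delta\in(-9\varepsilon,-7\varepsilon)$.

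At that point $g=2\varepsilon\cos3\theta+O(\varepsilon^3)$. The function $u=|x|^6\varphi(x/|x|)$, extended by zero, solves (2).

Finally we use the theorem of Kinderlehrer and Nirenberg [8]: a $C^1$ boundary is analytic if some function that is $C^2$ up to it has zero Cauchy data there and a nonvanishing analytic Laplacian. Since $H_\delta\ne0$ on $\partial C_\varepsilon\setminus\{0\}$, the function $g$ is analytic, and $\varphi\in C^\infty(\overline\omega)$. ∎

The proof also shows that $\|g\|_{C^{10}}+\|\varphi-\Phi_0\|_{C^{10}(\overline\omega)}\to0$ as $\varepsilon\to0$.

## 5. Proof of Theorem C

We construct a non-scattering ball and insert the cone at one of its boundary points.

### Step 1. A ball that does not scatter a 25-dimensional space of waves

**Lemma 4.** *Given $k>0$, there are a ball $B=\{|x-Re_3|<R\}$ and a smooth radial contrast $q_B>0$ on $\overline B$ with the following property. For every real homogeneous harmonic quartic $H\neq0$, some real Herglotz wave $v=H+O(|x|^5)$ does not scatter from $(B,q_B)$.*

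*Proof.* Let $y$ denote position relative to the centre. Let $\mathcal V$ be the 25-dimensional space spanned by the Herglotz waves $j_l(k|y|)Y(y/|y|)$, with $Y\in\mathcal H_l$ and $l\le4$.

Let $\mathcal J$ be the space of real polynomials $p$ of degree at most four with $(\Delta+k^2)p=O(|x|^3)$. It contains every harmonic quartic. The lowest homogeneous part of each of its elements is harmonic, so $\dim\mathcal J\le25$.

Taking the 4-jet at a point $y_0$ maps $\mathcal V$ to $\mathcal J$. This map is injective for $y_0=0$, hence bijective for all small $y_0$. Fix $R$ so small that it is bijective for $y_0=-Re_3$. It now suffices to make every wave in $\mathcal V$ non-scattering.

For a radial contrast $q$, the separated solutions are $|y|^{-1/2}f_l(t)Y$, where $t=\log|y|$ and
$$f_l''+\big(b(t)-\nu_l^2\big)f_l=0,\qquad b=k^2(1+q)e^{2t},\qquad\nu_l=l+\tfrac12 .$$
The regular solution satisfies $f_l\sim e^{\nu_lt}$ as $t\to-\infty$. Put
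$$\Theta(t)=\big([f_l(t):f_l'(t)]\big)_{l=0}^4\in(\mathbb{RP}^1)^5 .$$
We need $\Theta(\log R)$ to equal its value $\Theta_0$ for $q=0$.

Choose $b_0>\max(\nu_4^2,k^2R^2)$ so that the five numbers $(b_0-\nu_l^2)^{1/2}$ are rationally independent. This excludes only countably many $b_0$, since these are linearly independent analytic functions of $b_0$. Take a smooth $b>0$ with $b=e^{2t}$ near $-\infty$ and $b=b_0$ for $t\ge0$.

A variation $\dot b\in C_c^\infty(-\infty,0)$ satisfies the Wronskian identity
$$(f_l\dot f_l'-f_l'\dot f_l)(0)=-\int\dot b\,f_l^2\,dt .$$
The functions $f_l^2$ have different decay rates, so they are linearly independent. By the inverse function theorem, $\Theta(0)$ covers an open set $\mathcal O$ as $b$ ranges over a small five-parameter family of such perturbations. Throughout this family, $b\ge c_0e^{2t}$ on $t\le0$, for a fixed $c_0>0$.

For $t\ge0$, the evolution of $\Theta$ is conjugate to a linear flow on the torus with rationally independent frequencies. By Kronecker's theorem, the backward orbit of $\Theta_0$ enters $\mathcal O$ at arbitrarily large times $T$. For each such $T$, some member of the family has $\Theta(T)=\Theta_0$.

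Replace that $b(t)$ by $b(t+T-\log R)$. On $[\log R-T,\log R]$, the new function equals $b_0>k^2e^{2t}$. For smaller $t$ it is at least $c_0R^{-2}e^{2T}e^{2t}$, which exceeds $k^2e^{2t}$ if $T$ is large. The corresponding contrast is positive and smooth, and it is constant near the centre. ∎

Fix $B$ and $q_B$, which do not depend on $\varepsilon$. Extend $q_B$ smoothly to $\mathbb R^3$, and put
$$\mathcal P=\Delta+k^2(1+q_B),\qquad c=-k^2q_B(0).$$
Take $\varepsilon$, $\delta$, $C=C_\varepsilon$ and $u$ from Theorem B, and take $v=H_\delta+O(|x|^5)$ from Lemma 4.

The ball is $B=\{d_B>0\}$, with $d_B=z-|x|^2/(2R)$. Its scattered wave has zero Cauchy data, so in $B$ it equals $d_B^2W_B$ for some $W_B\in C^\infty(\mathbb R^3)$. Thus $\mathcal P(v+d_B^2W_B)=0$ in $B$. A harmonic polynomial divisible by $z^2$ is zero, so comparing Taylor terms at $0$ gives
$$W_B=c\,\Phi_\delta/z^2+O(|x|^5). \tag{14}$$

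### Step 2. A local model at the vertex

We say that $F=O(|x|^a)$ *with $i$ derivatives* if $|\nabla^jF|\lesssim|x|^{a-j}$ for $j\le i$.

Let $\gamma$ be a fixed smooth cutoff, homogeneous of degree zero, equal to $1$ near $\{z=0\}$ and to $0$ near the $z$-axis. For small $\varepsilon$ we have $C=\{d_C>0\}$, where $d_C=z-\gamma\,rg(\theta)$.

In $C$ we can write $u=d_C^2W_C$, with $W_C$ homogeneous of degree four and smooth on $\overline C\setminus\{0\}$. Since $H_\delta\neq0$ on $\partial\omega$, also $W_C\ne0$ there. Apply Stein's extension operator [12, Ch. VI] to $W_C-\Phi_0/z^2$ on $\omega$. By the remark at the end of Section 4, this extends $W_C$ smoothly and homogeneously to $\mathbb R^3\setminus\{0\}$, with
$$d_C\to z,\qquad W_C\to\Phi_0/z^2\qquad\text{in }C^4(S^2)\text{ as }\varepsilon\to0. \tag{15}$$

**For (b),** put $d_*=d_C$ and $W_*=cW_C$. Then, near $0$ and with all derivatives,
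$$\mathcal P(v+d_*^2W_*)=O(|x|^5)\quad\text{in }\{d_*>0\}. \tag{16}$$

**For (a),** we correct $d_*$ and $W_*$ so that the residual in (16) vanishes to infinite order at $0$. A *term of order $a$* is a finite sum
$$|x|^a\sum_i(\log|x|)^iY_i(x/|x|)$$
with smooth coefficients $Y_i$. We seek formal series
$$d_*\sim d_C+\sum_{j\ge1}d_j,\qquad W_*\sim cW_C+\sum_{j\ge1}W_j,$$
with $d_j$ of order $1+j$ and $W_j$ of order $4+j$.

The term of order four in the residual vanishes in $C$. For $j\geq1$, its term of order $4+j$ is
$$\Delta\big(2c\,d_CW_Cd_j+d_C^2W_j\big)+e_j,$$
where $e_j$ depends only on earlier choices.

We first solve $\Delta f=-e_j$ in $C$, with $f=0$ on $\partial C$ and $f$ of order $a=6+j$. With $t=\log|x|$ and $f=|x|^aF$, the operator acting on $F$ is
$$\big(\partial_t^2+(2a+1)\partial_t\big)+\big(\Delta_S+a(a+1)\big).$$
Split off the finite-dimensional Dirichlet kernel of the second summand on $\omega$. On this kernel we use that the first summand is onto on polynomials in $t$. On its orthogonal complement the second summand is invertible, and we solve by descending induction on the power of $t$. The coefficients obtained are smooth on $\overline\omega$.

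The functions $W_C$ and $d_C$ have no common zero on $\overline\omega$. A partition of unity therefore gives terms $d_j,W_j$ with $f/d_C=2cW_Cd_j+d_CW_j$ in $C$. Extend their coefficients smoothly to $S^2$. This completes the induction.

Sum the two series by Borel's method, multiplying the $j$th terms by cutoffs supported in sufficiently small balls. Every term in the expansion of the residual vanishes in $C$, hence to infinite order on $\partial C\setminus\{0\}$. Near $0$, the set $\{d_*>0\}$ lies within angular distance $O(|x|^{1/2})$ of $C$. So (16) holds with $5$ replaced by any exponent.

In both cases, $d_*-d_C=O(|x|^{3/2})$ and $W_*-cW_C=O(|x|^{9/2})$, with all derivatives.

### Step 3. Gluing

Fix $\xi_0\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and put $\xi=\xi_0(\cdot/\rho)$. Define
$$d=\xi d_*+(1-\xi)d_B,\qquad W=\xi W_*+(1-\xi)W_B,$$
$$\Omega=\{d>0\},\qquad U_1=v+d^2W,\qquad e=\mathcal PU_1 .$$
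Then $e=0$ in $\Omega\setminus\operatorname{supp}\xi$.

Let $\eta>0$ be small. By (14) and (15), we can choose first $\varepsilon$ and then $\rho$ so that on $0<|x|\le2\rho$, with four derivatives,
$$d-z=O(\eta|x|),\qquad W-c\Phi_0/z^2=O(\eta|x|^4),\qquad U_1-H_0=O(\eta|x|^4). \tag{17}$$
Since $\mathcal Pv=k^2q_Bv$ and $\Delta(c\Phi_0)=-k^2q_B(0)H_0$, we can also ensure that, with two derivatives,
$$e=O(\eta|x|^4). \tag{18}$$
The implied constants in (17) and (18) do not depend on $\eta$.

By the first estimate in (17), $\Omega$ arises from $B$ by replacing a small piece of $\partial B$ with a graph of Lipschitz constant $O(\eta)$. This graph is smooth except at $0$, and the tangent cone of $\Omega$ at $0$ is $C$. So $\Omega$ has the geometric properties claimed.

### Step 4. Absorbing the error into the contrast

We would like to divide $e$ by $U_1$, but $U_1$ has zeros. We correct $U_1$ near them first.

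On the closed upper hemisphere, $H_0$ vanishes exactly on the two circles $(z/r)^2=\frac12\big(3\pm\sqrt{15/2}\big)$, and these zeros are simple. Fix a smooth cutoff $\beta$, homogeneous of degree zero, equal to $1$ near these circles and supported where $z>0$ and $\nabla H_0\ne0$.

For small $\eta$, (17) gives the following on $\overline\Omega\cap B_{2\rho}\setminus\{0\}$:

- $|\nabla U_1|\gtrsim|x|^3$ on $\operatorname{supp}\beta$;
- $|U_1|\gtrsim|x|^4$ on $\operatorname{supp}(1-\beta)$;
- $\beta=0$ near $\partial\Omega\setminus\{0\}$.

On this set define
$$a=-\frac{\beta e}{2|\nabla U_1|^2},\qquad J=\frac{(1-\beta)e}{U_1}+2a\Delta U_1+4\nabla a\cdot\nabla U_1+U_1\mathcal Pa .$$
Extend both functions by zero to the rest of $\overline\Omega\setminus\{0\}$. They are smooth there. By (17) and (18), $a=O(\eta|x|^{-2})$ with two derivatives. Hence $J=O(\eta)$ and $aU_1=O(\eta|x|^2)$.

Put $U=U_1+aU_1^2$. The product rule gives
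$$\mathcal PU=e+2a|\nabla U_1|^2+U_1\big(2a\Delta U_1+4\nabla a\cdot\nabla U_1+U_1\mathcal Pa\big)=JU_1 .$$
Therefore $\Delta U+k^2(1+q)U=0$ in $\Omega$, where
$$q=q_B-\frac{J}{k^2(1+aU_1)} .$$
Since $q=q_B+O(\eta)$, it has a positive lower bound when $\eta$ is small.

In case (b), (16) gives $q-q_B=O(|x|)$ with all derivatives, so $q$ is Lipschitz. In case (a), all derivatives of $q-q_B$ vanish to infinite order at $0$. All derivatives of $q$ are then bounded on the Lipschitz domain $\Omega$, so $q$ extends to a smooth function on $\mathbb R^3$ by [12, Ch. VI].

Finally, $w=U-v=d^2W+aU_1^2$ has zero Cauchy data on $\partial\Omega\setminus\{0\}$. Near $0$ it is $O(|x|^6)$ with two derivatives. Its extension by zero is therefore a compactly supported $C^{1,1}$ solution of (1). This is the outgoing solution, and its far-field pattern is zero. ∎
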